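\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\cP}{\mathcal P}
\newcommand{\cL}{\mathcal L}
\newcommand{\cU}{\mathcal U}
\newcommand{\cD}{\mathcal D}
\newcommand{\cE}{\mathcal E}
\newcommand{\cJ}{\mathcal J}
\newcommand{\cK}{\mathcal K}
\newcommand{\fw}{\mathfrak w}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fb}{\mathfrak b}
\newcommand{\Sp}{\mathbb S^2}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\im}{\operatorname{Im}}

\begin{document}
\title[Nonlinear waves on extremal Kerr]{Nonlinear scalar perturbations of extremal Kerr and Kerr--Newman spacetimes}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
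We prove small-data global existence for systems of semilinear wave equations satisfying the null condition on extremal Kerr, and on every extremal Kerr--Newman spacetime. No symmetry is assumed, and the result holds up to and including the event horizon. Solutions decay like $\tau^{-1}$ at fixed radius and like $\tau^{-1/2}$ on the horizon. If $|a|>M/2$, the first transversal derivative of a generic small solution grows on the horizon at the exact rate $\tau^{1/2}$ along a sequence of times. Thus the azimuthal instability of extremal Kerr survives the nonlinearity, but does not cause blow-up in finite time. The proof combines a Green's function bound that is polynomial in all frequencies with an energy inequality that loses no derivatives, although trapping and superradiance meet at the horizon.
\end{abstract}
\maketitle

\section{Introduction}

\subsection{Introduction}
A Kerr--Newman black hole of mass $M$, specific angular momentum $a$ and charge $e$ is extremal if $a^2+e^2=M^2$. The family runs from extremal Reissner--Nordstr\"om ($a=0$) to extremal Kerr ($|a|=M$), its only vacuum member. Linear waves on these spacetimes are unstable along the event horizon. A central question is whether such instabilities destroy the black hole in the nonlinear theory or remain asymptotic \cite{Daf}. The standard model problem is
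\begin{equation}\label{nw}
\Box_g\psi=A(\,\cdot\,,\psi)\,g^{\alpha\beta}\partial_\alpha\psi\,\partial_\beta\psi+O\big((|\psi|+|T\psi|)^3\big),
\end{equation}
where $T$ is the stationary Killing field.

For $a=0$, Angelopoulos, Aretakis and Gajic \cite{AAG} proved that small solutions of \eqref{nw} are global. Their proof rests on the boundedness of the first derivatives of $\psi$. On extremal Kerr this boundedness fails. Non-axisymmetric waves have transversal derivatives of size $\tau^{1/2}$ on the horizon, and they decay only like $\tau^{-1}$ elsewhere \cite{CGZ,Gaj}. Whether this stronger instability is compatible with global existence for nonlinear waves was left open in \cite[\S1.4.2]{AKU}; see also the introductions of \cite{Gaj,AU}. We show that it is, for every extremal Kerr--Newman spacetime.

\subsection{Linear and nonlinear waves on sub-extremal black holes}
Boundedness and decay for linear waves on Kerr with $|a|<M$ are due to Dafermos, Rodnianski and Shlapentokh-Rothman \cite{DRS}, using mode stability \cite{Whi,SR}. Equations with the null condition were treated by Luk \cite{Luk} for $|a|\ll M$, and by Dafermos, Holzegel, Rodnianski and Taylor \cite{DHRT} for $|a|<M$. For the Einstein equations in the full sub-extremal range see \cite{Hin,Sze}. These works use the redshift effect, which is absent at extremality.

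\subsection{Related works on extremal black holes}
\subsubsection{Linear waves}
Aretakis discovered the horizon instability and proved decay for axisymmetric waves on extremal Kerr \cite{Are1,Are2}. Teixeira da Costa \cite{TdC} proved mode stability. The rates $\tau^{\pm1/2}$ were predicted by Casals, Gralla and Zimmerman \cite{CGZ}. Gajic \cite{Gaj} proved them for a fixed azimuthal mode, under a qualitative integrability assumption. Fang, Giorgi and Wan \cite{FGW} proved boundedness and decay without symmetry on extremal Kerr--Newman with $|a|\ll M$, at a rate slightly slower than $\tau^{-1/2}$. Pointwise boundedness on extremal Kerr is listed as open in \cite{AKU2}. We therefore prove all the linear estimates that we need.

\subsubsection{Nonlinear waves}
On extremal Reissner--Nordstr\"om, \eqref{nw} was solved in spherical symmetry by Angelopoulos \cite{Ang} and in general in \cite{AAG}. Angelopoulos and Unger \cite{AU} found a proof from weaker estimates, designed with extremal Kerr in mind. The self-gravitating spherically symmetric problem is treated in \cite{AKU,AKU2}. Aretakis \cite{Are3} showed that, without a null condition at the horizon, arbitrarily small solutions can blow up in finite time. To our knowledge, the literature contains no global existence theorem for \eqref{nw} without symmetry on any rotating extremal black hole.

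\subsection{The main theorems}
\subsubsection{Notation}
We normalize $M=1$ and $0\le a\le1$. In Boyer--Lindquist coordinates $(t,r,\theta,\varphi_{BL})$ put $\rho^2=r^2+a^2\cos^2\theta$ and
\[
x=r-1,\quad s=\log x,\quad z=\frac xr,\quad y=z(1-z),\quad \zeta=\tanh s,\quad n=\frac{r^2+a^2}{x}.
\]
Then $n\ge4$ and $n\simeq y^{-1}\simeq e^{|s|}$. We use the coordinates $(\tau,z,\theta,\varphi)$, where
\[
\tau=t-\int_0^s\zeta n\,ds',\qquad \varphi=\varphi_{BL}-\int_0^s\frac{a\zeta}{x}\,ds'.
\]
They cover $\mathcal M=\mathbb R_\tau\times[0,1]_z\times\Sp$. The event horizon is $\mathcal H^+=\{z=0\}$, on which $\tau$ is an advanced time, and null infinity is $\mathcal I^+=\{z=1\}$. Set
\[
T=\partial_\tau,\quad\Phi=\partial_\varphi,\quad Y=\partial_z,\quad D=yY,\quad K=(1+a^2)T+a\Phi,\quad H=(1-z)^2K+z(2-z)T.
\]
The Killing field $K$ generates $\mathcal H^+$, and $Y=r^2\partial_r$ is transversal to it. Let $\nabla$, $\Delta$ and $\Omega=(\Omega_1,\Omega_2,\Omega_3)$ be the gradient, Laplacian and rotation fields of the unit sphere. For $\tau\geq1$ we write
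\[
|f|_l(\tau,z)=\sum_{i+j\le l}\sup_{\Sp}|\nabla^jT^if|,\qquad y_\tau=y+\tau^{-1}.
\]

We work with $\phi=r\psi$ and $\cP=r\rho^2\Box_g\,r^{-1}$. With $\mathcal Q=\Delta+2aT\Phi+a^2\sin^2\theta\,T^2$, the Boyer--Lindquist expression for $\Box_g$ gives
\begin{equation}\label{P}
\begin{split}
\cP&=y^{-1/2}\big[(D-\zeta y^{-1}H)^2-y^{-2}H^2-\tfrac14+\mathcal Q\big]y^{1/2}\\
&=Yy^2Y-2\zeta HY-[Y,\zeta H]-4(1-2y)^{-2}H^2+\mathcal Q-2y .
\end{split}
\end{equation}
This is a smooth wave operator on $\mathcal M$. Its inverse metric $\mathcal G$ satisfies $\mathcal G(d\tau,d\tau)\le-3$, and both boundaries are outgoing null hypersurfaces. The usual local theory therefore applies to data that are smooth on $\{\tau=1\}=[0,1]\times\Sp$, with no boundary conditions. Compactly supported data that do not vanish on the horizon are included.

\begin{definition}\label{adm}
Let $\phi$ take values in $\mathbb R^d$ and put $\bar\partial\phi=(\phi,T\phi,\Omega\phi,D\phi)$. The equation
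\begin{equation}\label{eq}
\cP\phi=F,\qquad F=F_1(\,\cdot\,,\bar\partial\phi)+F_2(\,\cdot\,,\bar\partial\phi)\big[(1-z)K\phi,\,Y\phi\big],
\end{equation}
satisfies the \emph{null condition} if $F_1$ vanishes to second order at $\bar\partial\phi=0$ and $F_2$ takes values in bilinear maps. We require that $F_1$, $F_2$ and all their derivatives with respect to $T,Y,\Omega$ and $\bar\partial\phi$ be bounded on $\mathcal M\times\{|\bar\partial\phi|\le1\}$.
\end{definition}

To see that \eqref{nw} is of this form, note that $\psi=(1-z)\phi$. Up to smooth factors and symmetrization, $r\rho^2g^{-1}(d\psi,d\tilde\psi)$ consists of
\[
(1-z)(D\phi-z\phi)(D\tilde\phi-z\tilde\phi),\qquad H\phi\,\big((1-z)Y\tilde\phi-\tilde\phi\big),
\]
and products of $T$ and $\Omega$ derivatives. Moreover
\begin{equation}\label{KH}
(1-z)K=(1-z)H+y(2-z)(K-T).
\end{equation}
So Definition \ref{adm} covers \eqref{nw} when its coefficients are smooth on $\mathcal M$, uniformly in $\tau$. It covers wave maps into any Riemannian manifold. It imposes no structure on the quadratic terms in compact subsets of $\{1<r<\infty\}$.

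\subsubsection{Statement of the theorems}
\begin{theorem}\label{main}
There is an absolute constant $l_0$ with the following property. Let $0\le a\le1$, and let \eqref{eq} satisfy the null condition. There is $\epsilon_0>0$ such that all smooth data $(\phi,T\phi)|_{\tau=1}$ of size $\epsilon\le\epsilon_0$ in $C^{l_0}$ give rise to a unique smooth solution on $\mathcal M\cap\{\tau\ge1\}$.
\end{theorem}

\begin{theorem}\label{qual}
Let $\delta>0$ be small, and let $\epsilon_0$ be small depending on $\delta$. The solutions of Theorem \ref{main} satisfy
\begin{equation}\label{dec}
|r\psi|_3\lesssim\epsilon\,\tau^{-1}y_\tau^{-1/2}\min(y^{-1},1+\tau y)^\delta .
\end{equation}
In particular $|\psi|\lesssim_r\epsilon\tau^{-1}$ at each fixed $r>1$. On $\mathcal H^+$,
\begin{equation}\label{hor}
|\psi|\lesssim\epsilon\tau^{-1/2},\qquad|K\psi|\lesssim\epsilon\tau^{-3/2+\delta},\qquad|Y\psi|\lesssim\epsilon\tau^{1/2}.
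\end{equation}
If $a>1/2$, there is an open and dense set of smooth data $\mathbf d$ such that, for all sufficiently small $\epsilon$ depending on $\mathbf d$, the solution with data $\epsilon\mathbf d$ satisfies
\begin{equation}\label{inst}
\limsup_{\tau\to\infty}\,\tau^{1/2}\sup_{\Sp}|\psi|\simeq_{\mathbf d}\epsilon,\qquad
\limsup_{\tau\to\infty}\,\tau^{-1/2}\sup_{\Sp}|Y\psi|\simeq_{\mathbf d}\epsilon\qquad\text{on }\mathcal H^+ .
\end{equation}
\end{theorem}

\subsection{The main difficulties}
First, there is no coercive conserved energy. On extremal Kerr, trapped null geodesics accumulate at the horizon, with frequencies that tend to the superradiant threshold. The separation of trapping from superradiance used in \cite{DRS} degenerates there.

Second, the rate $\tau^{-1}$ is not integrable, and it is the true rate in the region where trapping occurs. Any loss in it, even a logarithmic one, would spoil the polynomial bound on the top-order energy that we use.

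Third, the nonlinearity contains the growing factor $Y\phi$. The near-horizon scaling $x\sim\tau^{-1}$ of \cite{GZ} suggests that the factor $K\phi$ compensates for this. But $K$ is not causal near the horizon, so its energy does not control $K\phi$.

\subsection{Overview and method of proof}
\mbox{}

1. \textbf{(Rotation of the radial variable)} The radial equation has a reflection symmetry that exchanges the horizon and infinity. Along a complex ray through its fixed point, the equation becomes dissipative. This bounds the Wronskian from below by a power of the frequency, uniformly up to both thresholds (Section \ref{green}). Earlier proofs of mode stability use integral transforms \cite{Whi,SR,TdC}; complex contours in $r$ appear in \cite{AMPW}.

2. \textbf{(Decay with a loss of derivatives)} Two derivatives of the resolvent in the frequency give \eqref{dec} with no logarithmic loss, and faster decay for $K\phi$ (Section \ref{linear}). Deducing decay from such regularity of the resolvent is a known method; see \cite{HinP}.

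3. \textbf{(An energy inequality with no loss of derivatives)} As in \cite{DRS}, we let a conserved current change sign inside the potential barrier. In the variable $s$ the barrier keeps a definite width, even as it moves towards the horizon. This gives an estimate on each dyadic time scale, in a norm adapted to that scale (Section \ref{energy}).

4. \textbf{(Slow growth and interpolation)} We show that the energy of order $2J$ grows at most like $\tau^{C+4\delta J}$. Interpolation then recovers the derivatives lost in step 2. Transversal derivatives are estimated along characteristics, as in \cite{Ang,AAG,AU} (Section \ref{boot}).

\smallskip
Throughout, $0<\delta\le1/100$. Implicit constants may depend on $a$, $\delta$, $F$ and the number of derivatives. An exponent denoted by $C$ is absolute, unless stated otherwise.

\section{The radial Green's function}\label{green}

\subsection{Outgoing solutions}
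Let $\cP(\omega)$ be the action of $\cP$ on $e^{-i\omega\tau}\hat\phi$, where $\hat\phi$ has azimuthal number $m$ and $\im\omega\ge0$. Put
\[
k=(1+a^2)\omega-am,\qquad W=\omega x+2\omega+\frac kx=n\omega-\frac{am}x .
\]
Then $K$ acts as $-ik$ and $H$ acts as $-iyW$. We call $\omega=0$ and $k=0$ the \emph{thresholds}, and exclude them in this section. With
\begin{equation}\label{conj}
(u,f)=e^{i\int_0^s\zeta W}y^{1/2}(\hat\phi,\hat F),
\end{equation}
the equation $\cP(\omega)\hat\phi=\hat F$ becomes
\begin{equation}\label{Pom}
P(\omega)u:=\partial_s^2u+W^2u-\cL(\omega)u=f.
\end{equation}
Here
\[
\cL(\omega)=\tfrac14-\Delta-2am\omega+a^2\omega^2\sin^2\theta=\tfrac14-\frac{1}{\sin\theta}\partial_\theta\sin\theta\,\partial_\theta+B^2,\qquad B=\frac m{\sin\theta}-a\omega\sin\theta .
\]
On an eigenspace $\cL(\omega)=L^2$ we obtain Carter's radial equation \cite{Car},
\begin{equation}\label{ode}
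u''+Vu=f,\qquad V=W^2-L^2 .
\end{equation}
For real $\omega$ we have $L^2\ge1/4$. Set $N=2+|\omega|+|m|+|L|$.

Let $b=\sqrt{\omega k}$, where $\arg b$ is the mean of $\arg\omega,\arg k\in[0,\pi]$. In either of the variables $\varrho=\omega x$ and $\varrho=k/x$ we have $W=\varrho+2\omega+b^2/\varrho$. So the homogeneous equation is the same in both. For $|\varrho|\ge N$, the function $v=\varrho^{1/2}u$ solves
\[
\partial_\varrho^2v+\big(1+4\omega\varrho^{-1}+O(N^2\varrho^{-2})\big)v=0.
\]
The standard Volterra iteration along rays \cite[Ch.~7]{Olv} gives a solution $\cU(\varrho)$, analytic in the parameters, with
\begin{equation}\label{jost}
\cU=e^{i\varrho}\varrho^{2i\omega-1/2}\big(1+O(N^2/\varrho)\big),\qquad\partial_\varrho\cU=i\,\cU\,\big(1+O(N^2/\varrho)\big).
\end{equation}
This holds for $0\le\arg\varrho\le\pi$ and $|\varrho|\ge\varrho_1:=C_0N^2$, where $C_0$ is a large absolute constant.

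The outgoing solutions are $u_+=\cU(\omega x)$ and $u_-=\cU(k/x)$. Let $\fw=u_-u_+'-u_-'u_+$. We evaluate $\fw$ at the complex point $x=b/\omega$, where $\omega x=k/x=b$. With $U(\sigma)=\cU(be^\sigma)$, this gives
\begin{equation}\label{wr}
\fw=2U(0)U'(0),\qquad U''+VU=0,\qquad W=2\omega+2b\cosh\sigma .
\end{equation}
If $\im b>0$, then $U$ decays as $\sigma\to\infty$, and
\begin{equation}\label{rot}
-U'(0)\overline{U(0)}=\int_0^\infty\big(|U'|^2-V|U|^2\big)\,d\sigma .
\end{equation}

For real $\omega$ we may assume $\omega>0$, by complex conjugation. If $k<0$, which is the superradiant case, we multiply $u_-$ by $e^{2\pi\omega}$ and $U$ by $e^{\pi\omega}$. Then \eqref{wr} still holds, and $|\im(\bar u_\pm u_\pm')|=1$ in all real cases.

\subsection{The Wronskian}
\begin{lemma}\label{wron}
(i) If $\im\omega>0$, then $|\fw|\ge\frac{\im\omega}{2|\omega|}\int_0^\infty|U|^2d\sigma>0$.

(ii) If $\omega$ is real, then $|\fw|\gtrsim N^{-6}$. Moreover $|u_\mp|\le(1+|\fw|)|u_\pm|$, and the same inequality holds for the derivatives.
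\end{lemma}

\begin{proof}
(i) Pair the angular equation with a normalized eigenfunction $S$, and use $b^2+am\omega=(1+a^2)\omega^2$. This gives
\[
\frac{-V}{-i\omega}=\frac{\frac14+\|\nabla S\|^2}{-i\omega}+\big(6+2a^2-a^2\|\sin\theta\,S\|^2\big)(-i\omega)+8(-ib)\cosh\sigma+2(-ik)\cosh2\sigma .
\]
Every term has positive real part. Divide \eqref{rot} by $-i\omega$ and take real parts.

(ii) Write $u_-=A_1\bar u_++A_2u_+$. Then $|\fw|=2|A_1|$. Conservation of flux gives $|A_1|^2-|A_2|^2=\operatorname{sgn}k$. This proves the second claim, by symmetry between $u_+$ and $u_-$. It also gives $|\fw|\ge2$ when $k>0$.

Now let $k<0$, so that $b=i|b|$ and $0<\omega<am/(1+a^2)$. Then $2|b|\le m$ and $L^2\ge m(m+1)-2am\omega\ge m$. Put $h=2|b|\cosh\sigma$. We have $h\le h'+L^2$, $h''=h$ and
\[
-V=L^2+(h-2i\omega)^2.
\]
Take the real part of \eqref{rot} if $\omega\le1/4$, and the imaginary part otherwise. In both cases
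\begin{equation}\label{wlow}
|\fw|\gtrsim\int_{\sigma_*}^\infty h|U|^2d\sigma,\qquad\sigma_*=\min\{\sigma\ge0:h\ge1/4\}.
\end{equation}
The function $v=e^{h'-2i\omega\sigma}U$ solves $v''-2(h-2i\omega)v'-(h'+L^2)v=0$. So $E=(h'+L^2)|v|^2-|v'|^2$ satisfies
\[
E'=h|v|^2-4h|v'|^2\le E\qquad\text{for }\sigma\ge\sigma_* .
\]
Define $\sigma_1$ by $|b|e^{\sigma_1}=C_1N^4$, with $C_1$ large. At $\sigma_1$, \eqref{jost} shows that $h'|v|^2$ is close to $1$ and that $|v'|\lesssim N^2|v|$. Hence $E(\sigma_1)\ge1/2$. Therefore $E\ge e^{\sigma-\sigma_1}/2\gtrsim hN^{-4}$ on $[\sigma_*,\sigma_1]$, which implies $|v|^2\gtrsim N^{-6}$ there. Since $h'(\sigma_*)\le1/4$, the integral in \eqref{wlow} is at least a constant times $N^{-6}\int_{\sigma_*}^{\sigma_1}h''e^{-2h'}d\sigma\gtrsim N^{-6}$.
\end{proof}

\subsection{Bounds for the kernel}
For real $\omega$ let $G(s,\tilde s)=u_-(\min(s,\tilde s))\,u_+(\max(s,\tilde s))/\fw$. By \eqref{conj}, the corresponding solution is $\hat\phi(z)=\int_0^1\cK(z,\tilde z)\hat F(\tilde z)\,d\tilde z$, where $|\cK|=|G|(y\tilde y)^{-1/2}$. A tilde always denotes evaluation at the second point. For $0<\kappa\le1$ define
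\[
p_\kappa(z)=(y+\kappa)^{-1/2}\min(y^{-1},1+y/\kappa)^\delta .
\]
This is nonincreasing in $\kappa$, while $\kappa^{1/2+\delta}p_\kappa$ is nondecreasing. From now on
\[
\kappa=\min(1,|k|)\ \text{ for }z\le\tfrac12,\qquad\kappa=\min(1,|\omega|)\ \text{ for }z>\tfrac12,\qquad p=p_\kappa .
\]

\begin{proposition}\label{kernel}
For real $\omega$,
\begin{equation}\label{K1}
|\cK(z,\tilde z)|\lesssim N^Cp(z)p(\tilde z).
\end{equation}
There is $c=c(a,\delta)>0$ such that, if $am\ne0$ and $|\omega|\le c$, then
\begin{equation}\label{K2}
|\cK(z,\tilde z)|\lesssim N^C(\tilde y+\tilde\kappa)^{-\delta}\qquad\text{for }z\le\tfrac12 .
\end{equation}
\end{proposition}

\begin{proof}
Let $\cJ=[s_-,s_+]$ be the interval on which $|\omega|x\le\varrho_1$ and $|k|/x\le\varrho_1$. Either $W$ is positive and convex, or it is monotone with a zero. So $V$ first decreases and then increases, and $\{V<0\}$ is an interval, possibly empty, contained in $\cJ$.

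\emph{Step 1.} If $v''+Vv=\alpha\,\delta_{\tilde s}$ on $\cJ$, we claim that
\begin{equation}\label{vprime}
\sup_{\cJ}|v'|\lesssim|\alpha|+\sum_\pm\big(|v'|+N^2|v|\big)(s_\pm).
\end{equation}
In $\{V\ge0\}$, the quantity $(|v'|^2+V|v|^2)^{1/2}$ decreases as we move inwards from $s_\pm$, apart from a jump of size at most $|\alpha|$. In $\{V<0\}$, subtract from $v$ the appropriate multiple of the Dirichlet Green's function of that interval. By convexity, this Green's function has derivative at most $1$ in modulus. For the remaining homogeneous solution, $\re(v'\bar v)$ is nondecreasing and $(|v'|^2)'=2|V|\re(v'\bar v)$. So $|v'|$ is largest at an endpoint. This proves \eqref{vprime}.

It follows that $|v|$ is bounded by $d_0:=1+\operatorname{dist}(s,\partial\cJ)$ times the right side of \eqref{vprime}. For small $\omega$ we can do better. Put $\gamma=\frac12-\delta$ and choose $c$ with $16c^2\le\frac14-\gamma^2$. If $|\omega|\le c$, the interval $\cJ'=\{V\le-\gamma^2\}$ contains $\cJ''=\{|\omega|x\le c,\ |k|/x\le c\}$. Every point of $\cJ\setminus\cJ''$ lies within $O(\log N)$ of $\partial\cJ$. The maximum principle on $\cJ'$ then allows us to take $d_0=1+\log N$ instead. For every $\omega$, the definition of $s_\pm$ now gives
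\[
d_0\lesssim N\min(y^{-1},1+y/\kappa)^\delta\lesssim N^Cy^{1/2}p\qquad\text{on }\cJ .
\]

\emph{Step 2.} By \eqref{jost} and Lemma \ref{wron}(ii), both functions $u_\pm/\fw$ have Cauchy data $O(N^C)$ at both ends of $\cJ$. They are $O(N^Cy^{1/2}p)$ outside $\cJ$, and by Step 1 also on $\cJ$. This proves \eqref{K1} when the larger of $s,\tilde s$ is at least $s_+$, or the smaller is at most $s_-$. If $\tilde s\in\cJ$, it also shows that $G(\cdot,\tilde s)$ has Cauchy data $O(N^C\tilde y^{1/2}\tilde p)$ at $s_\pm$. A second application of Step 1 proves \eqref{K1}.

\emph{Step 3.} Let $am\ne0$ and $|\omega|\le c\le a/3$, so that $|k|\ge c$. Put $t_0=\log(|k|/c)\ge0$. If $\cJ''$ is empty or $\tilde s\le t_0$, then $\tilde y+\tilde\kappa\gtrsim N^{-1}$, and \eqref{K2} follows from \eqref{K1}. Otherwise $t_0\in\cJ'$, and for $s\le0$ we have
\[
G(s,\tilde s)=G(s,t_0)\,u_+(\tilde s)/u_+(t_0),\qquad|G(s,t_0)|\lesssim N^Cy^{1/2}.
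\]
Let $t_1\ge\log(c/|\omega|)$ be the right endpoint of $\cJ'$. On $[t_1,s_+]$, which has length $O(\log N)$, we have $|u_+|+|u_+'|\lesssim N^C$. This follows from the monotonicity in Step 1 where $V\ge0$, and from Gr\"onwall's inequality where $|V|\le\gamma^2$.

Let $v$ be the real homogeneous solution with $v(t_1)=1$ and $v'(t_1)=0$. On $\cJ'$ we have $v(s')\ge v(s'')\cosh\gamma(s''-s')$ for $s'\le s''$. The second solution $v\int_s^{t_1}v^{-2}$ is therefore at most $v/\gamma$, and so $|u_+|\lesssim N^Cv$. Conversely, since $u_+$ has unit flux, $v=\re(\alpha u_+)$ with $|\alpha|\lesssim N^C$. Hence $v\lesssim N^C|u_+|$. Treating $\tilde s\le t_1$ and $\tilde s\ge t_1$ separately, we find
\[
|u_+(\tilde s)/u_+(t_0)|\lesssim N^C(\tilde y+|\omega|)^\gamma(1+|\omega|/\tilde y)^{-1/2}.
\]
This is \eqref{K2}.
\end{proof}

\section{Decay estimates}\label{linear}

The aim of this section is the following estimate. Put
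\[
w_0=\tau^{-1}p_{1/\tau}(z),\qquad w=\tau^{-1}y_\tau^{-1/2-\delta}.
\]
Then $w_0$ is the weight in \eqref{dec}, and $w_0\lesssim w\lesssim\tau^{-1/2+\delta}$.

\begin{proposition}\label{decay}
There is an absolute constant $l_1$ such that the following holds for every $l$. Let $\phi$ be a smooth solution of $\cP\phi=F$ that vanishes for $\tau\le1$. If $\sum_{j\le2}|D^jF|_{l+l_1}\le\tau^{-15/8}y_\tau^{-1}$, then
\[
|\phi|_l\lesssim w_0\ \text{ everywhere},\qquad|K\phi|_l\lesssim\tau^{-3/2+\delta}\ \text{ for }z\le\tfrac12 .
\]
\end{proposition}

\subsection{Regularity of the resolvent}
In this subsection $\omega$ is real and is not a threshold. Put $\mu=\min(1,|\omega|,|k|)$, so that $\mu\le\kappa$.

Since $k\ne0$, the separated equation with a smooth source has a formal power series solution at $z=0$ with any prescribed value. Borel's lemma and a Volterra iteration turn this series into a smooth solution. The smooth homogeneous solution corresponds to $u_-$. The same holds at $z=1$, with $u_+$. Since $\fw\ne0$, there is exactly one solution that is smooth on $[0,1]$. Green's formula shows that it is given by $\cK$.

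\begin{lemma}\label{Ylem}
Let $q\gtrsim1$ satisfy $\tilde q\simeq q$ for $|s-\tilde s|\le1$, and $\tilde q\lesssim(y/\tilde y)q$ when $\tilde z$ lies between $z$ and the nearer endpoint. Let $j\in\{0,1\}$. If a smooth solution of the separated equation satisfies $|\hat\phi|+\sum_{i\le j+1}|D^i\hat F|\le q$, then
\[
\sum_{i\le j}|D^iY\hat\phi|\lesssim N^C(y+\kappa)^{-1}q .
\]
\end{lemma}

\begin{proof}
We treat $z\le1/2$; the other half is symmetric. Fix a small $c'>0$. Where $y\ge c'\kappa/(2N^2)$, the equation has the form $D^2\hat\phi+O(N^C)D\hat\phi+O(N^C)\hat\phi=\hat F$. Interpolation on $s$-intervals of length $N^{-C}$ gives the claim there.

Where $y\le c'\kappa/N^2$, \eqref{P} shows that $v=Y\hat\phi$ solves
\[
y^2Yv+\mathfrak av=g,\qquad\mathfrak a=2(1-2z)y+2i\zeta yW,\qquad g=\hat F+O(N^2)\hat\phi .
\]
Here $|\mathfrak a|\simeq|k|$ and $|D\mathfrak a|\lesssim Ny\lesssim|k|$. The function $v-g/\mathfrak a$ solves the same equation with source $-yD(g/\mathfrak a)$, and the integrating factor has modulus $y^2$. Hence
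\[
|v-g/\mathfrak a|\le y^{-2}\int_0^z\tilde y\,|D(g/\mathfrak a)|\,d\tilde z,\qquad\sup\frac{|v|}q\lesssim\kappa^{-1}\sup\frac{|g|+|Dg|}q .
\]
The term $O(N^2)yv$ in $Dg$ is absorbed when $c'$ is small. For $j=1$, repeat the argument for $Dv$. It solves the same equation with coefficient $\mathfrak a+(1-2z)y$ and source $Dg-(D\mathfrak a)v$.
\end{proof}

Commuting with $Y$ and taking $q=1$, the same argument bounds each $Y^j\hat\phi$ by a power of $N/\mu$ times a $C^{j+1}$ norm of $\hat F$. We may therefore sum over the eigenspaces of $\cL(\omega)$. We obtain an inverse $R(\omega)$ of $\cP(\omega)$ on $C^\infty([0,1]\times\Sp)$, bounded locally uniformly in $\omega$. By the resolvent identity it is smooth in $\omega$. The $\ell$-th eigenvalue has $N\gtrsim\ell$. So in the summed estimates, each factor $N^C$ costs an absolute number of derivatives in $\tau$ and on $\Sp$.

\begin{lemma}\label{symbol}
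Let $F$ be smooth and supported in $|\tau|\le1$, with $\sum_{j\le2}|D^jF|_{l+l_1}\le y^{-\alpha}$. Let either $\alpha=1/4$ and $I=1$, or $\alpha=3/4$ and $I=\mu^{-1/4}$. Then $\hat\phi=R(\omega)\hat F_m$ satisfies
\begin{align}
\mu^j|\partial_\omega^j\hat\phi|&\lesssim Ip&&(j=0,1,2),\label{S1}\\
\mu^j|\partial_\omega^j(k\hat\phi)|&\lesssim I\mu^{1/2-\delta}&&(j=1,2,\ z\le\tfrac12).\label{S2}
\end{align}
These bounds hold in $H^{l+2}(\Sp)$, with an additional factor $(1+|\omega|+|m|)^{-l-4}$ on the right.
\end{lemma}

\begin{proof}
We suppress the finitely many losses of derivatives, which determine $l_1$. We have $p\le y^{-1/2-\delta}$ and $p\le p_\mu\le\mu^{-\delta}(y+\mu)^{\delta-1/2}$. Therefore
\begin{equation}\label{ints}
\int_0^1p\,y^{-\alpha}dz\lesssim I,\qquad\int_0^1\frac{\mu p^2}{y+\kappa}\,dz\lesssim1 .
\end{equation}
So \eqref{K1} gives \eqref{S1} for $j=0$. Put $q=y^{-\alpha}+Ip$ and $q_1=\mu(y+\kappa)^{-1}q\le q$. By \eqref{ints}, $\int pq_1\,dz\lesssim I$.

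The operator $\partial_\omega\cP$ is a bounded multiple of $Y$ plus a term of order zero, and $\partial_\omega^2\cP$ has order zero. Now $\mu\partial_\omega\hat\phi=R(\omega)\hat F_1$, where $\hat F_1=\mu\partial_\omega\hat F-\mu(\partial_\omega\cP)\hat\phi$. Lemma \ref{Ylem} with $j=1$ gives $|\hat F_1|+|D\hat F_1|\lesssim q_1$. This proves \eqref{S1} for $j=1$. Next, $\mu^2\partial_\omega^2\hat\phi=R(\omega)\hat F_2$, where
\[
\hat F_2=\mu^2\partial_\omega^2\hat F-\mu^2(\partial_\omega^2\cP)\hat\phi-2\mu(\partial_\omega\cP)(\mu\partial_\omega\hat\phi).
\]
Lemma \ref{Ylem} with $j=0$, applied to $\mu\partial_\omega\hat\phi$, gives $|\hat F_2|\lesssim q_1$. This proves \eqref{S1}.

For $z\le1/2$ we have $p\le\kappa^{-1/2}$. So \eqref{S2} follows from \eqref{S1} if $\mu\ge c$ or $|k|\le2\mu$. In the remaining case $am\ne0$ and $\mu=|\omega|\le c$. Then $p\lesssim1$ for $z\le1/2$, and \eqref{K2} gives, for $j=1,2$,
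\[
\mu^j|\partial_\omega^j\hat\phi|\lesssim\int_0^1(y+\kappa)^{-\delta}q_1\,dz\lesssim\mu^{1-\delta-\alpha}+I\mu^{1/2-\delta}\lesssim I\mu^{1/2-\delta}.\qedhere
\]
\end{proof}

\subsection{The forward solution}
\begin{lemma}\label{causal}
Let $F$ be smooth and compactly supported in $\tau$. The solution of $\cP\phi=F$ that vanishes in the past has azimuthal modes $\phi_m=\frac1{2\pi}\int_{\mathbb R}e^{-i\omega\tau}R(\omega)\hat F_m(\omega)\,d\omega$.
\end{lemma}

\begin{proof}
Fix $m$; in this proof all constants and exponents may depend on it. We may assume that $F$ is supported in $0<z<1$. Indeed, when we remove a cutoff in $z$, the left side converges by the energy estimate on bounded time intervals, and the right side by \eqref{K1} and dominated convergence.

\emph{Step 1: the upper half-plane.} Let $\im\omega>0$ and $\mathcal V=\{u\in H^1(\mathbb R_s\times\Sp):nu\in L^2\}$. Choose a smooth function $\Theta(s)\in(-\frac\pi2,\frac\pi2)$ that equals $\arg(-i\omega)$ for $s\gg0$ and $\arg(-ik)$ for $s\ll0$. Then $\re(-e^{-i\Theta}W^2)+O(1)\gtrsim n^2$. So $-e^{-i\Theta}P(\omega)$ satisfies G{\aa}rding's inequality on $\mathcal V$. The inclusion $\mathcal V\subset L^2$ is compact, and hence $P(\omega):\mathcal V\to\mathcal V^*$ is Fredholm of index zero.

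By elliptic regularity its kernel is invariant under $\cL(\omega)$. A nontrivial kernel would thus contain a separated solution, which would be a multiple of both $u_+$ and $u_-$. Lemma \ref{wron}(i) excludes this. So $P(\omega)^{-1}$ is holomorphic for $\im\omega>0$.

We also have the identity
\[
\re\langle-Pu,-i\omega u\rangle=\im\omega\int|u'|^2+|\nabla u|^2+\Big(\tfrac14+|\omega|^2(n^2-a^2\sin^2\theta)-\frac{a^2m^2}{x^2}\Big)|u|^2 .
\]
It gives $\|P(\omega)^{-1}\|_{L^2\to L^2}\lesssim|\omega|/\im\omega$ for $|\omega|\ge2|m|+1$.

The energy of $\phi_m$ grows at most exponentially. For large $\im\omega$, its Fourier--Laplace transform therefore corresponds under \eqref{conj} to $u=P(\omega)^{-1}f$. Pair this transform with a test function supported in $0<z<1$. The result $g(\omega)$ extends holomorphically to $\im\omega>0$.

\emph{Step 2: the real axis.} Fix $\Xi\ge2|m|+1$. For real $\omega\in[-\Xi,\Xi]$, the eigenvalues of $\cL(\omega)$ are simple and equal to $\ell(\ell+1)+O(1)$. Their Riesz projections $\Pi_\ell(\omega)$ therefore extend holomorphically, with uniform bounds, to a rectangle $|\re\omega|\le\Xi$, $0\le\im\omega\le\eta_0$. Applied to smooth functions, they and their adjoints decay rapidly in $\ell$, and they sum to the identity. Write $g=\sum g_\ell$ accordingly.

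Each $g_\ell$ is given by the Green's function of \eqref{ode}. By Lemma \ref{wron}, it is continuous up to the real axis away from the thresholds. There its boundary values are those given by $R(\omega)$. The function $(\omega^2-\Xi^2)g_\ell$ is $O((1+\ell)^{-2})$ on the boundary of the rectangle. On the top and the sides this follows from Step 1, and on the bottom from \eqref{K1}.

Near a threshold we have $|g_\ell|\lesssim_\ell(\im\omega)^{-C_\ell}$. Indeed, Lemma \ref{wron}(i) and \eqref{jost} give $|\fw|\gtrsim_\ell\im\omega$. Gr\"onwall's inequality along the rays $\varrho=\omega x$ and $\varrho=k/x$ bounds $u_\pm$ by a power of $|\omega k|^{-1}$ on compact sets of $s$.

Now remove half-discs of radius $\varepsilon$ around the thresholds. On their arcs, the harmonic measure seen from a fixed point has density $O(\varepsilon)$ with respect to the angle. The angular integral of $\log^+|g_\ell|$ is $O_\ell(\log(1/\varepsilon))$. The arcs therefore contribute nothing as $\varepsilon\to0$, and the maximum principle gives $(\omega^2-\Xi^2)g_\ell=O((1+\ell)^{-2})$ throughout the rectangle.

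Since $\Xi$ is arbitrary, $g$ converges locally boundedly, almost everywhere on $\mathbb R$, to the value given by $R(\omega)$. For $|\re\omega|\ge2|m|+1$ and bounded $\im\omega$, Step 1 gives $|g|\lesssim|\omega|^{-2}/\im\omega$. Moving the inversion contour to $\im\omega=1/\tau$ shows that the pairing of $\phi_m$ with the test function is tempered in $\tau$. Its Fourier transform is then the boundary value of $g$.
\end{proof}

\subsection{Proof of Proposition \ref{decay}}
First let $F$ be as in Lemma \ref{symbol}, and let $\tau\ge1$. For $|\tau|\le1$ it is enough to note that the bound \eqref{S1} is integrable in $\omega$.

Take $\alpha=1/4$ and cut off the Fourier integral smoothly at $\mu\simeq1/\tau$. Integrate by parts twice in the outer part. The monotonicity properties of $p_\mu$ give
\begin{equation}\label{unit1}
|\phi|_l\lesssim\int_0^{1/\tau}p_\mu\,d\mu+\tau^{-2}\int_{1/\tau}^1\mu^{-2}p_\mu\,d\mu+\tau^{-2}p_1\lesssim w_0 .
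\end{equation}

Now let $z\le1/2$. Put $\gamma=\frac12-\delta$ if $\alpha=\frac14$, and $\gamma=\frac14-\delta$ if $\alpha=\frac34$. By \eqref{S2}, $k\hat\phi$ has one-sided limits at the thresholds. The same splitting shows that its pointwise derivative has Fourier transform $O(|\tau|^{-\gamma})$. Thus $\tau K\phi_m$ is $O(|\tau|^{-\gamma})$ plus at most two exponentials $e^{-i\omega\tau}$, which come from the jumps. Since $\phi_m=0$ for $\tau\le-1$, the jumps vanish. Therefore
\begin{equation}\label{unit2}
|K\phi|_l\lesssim\tau^{-1-\gamma}.
\end{equation}

For general $F$, use a partition of unity to write $F=\sum_{i\ge1}F_i$, with $F_i$ supported in $|\tau-i|\le1$. After a time translation, $F_i$ satisfies the hypothesis of Lemma \ref{symbol} up to a factor $O(i^{-7/8-\alpha})$. By \eqref{unit1},
\[
|\phi|_l\lesssim\sum_{i\le\tau+1}i^{-9/8}w_0(1+|\tau-i|,z)\lesssim w_0+\tau^{-9/8}\log(1+\tau)\,p_{1/\tau}\lesssim w_0 .
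\]
For $K\phi$, use \eqref{unit2} with $\alpha=1/4$ when $i\le\tau/2$, and with $\alpha=3/4$ when $i>\tau/2$. The two sums are $O(\tau^{-3/2+\delta})$ and $O(\tau^{-13/8})$. \qed

\section{Energy inequalities}\label{energy}

The operator $Z=-\Delta-(1+a^2\sin^2\theta)T^2$ is elliptic on $\mathbb R_\tau\times\Sp$. It commutes with $\cP$, because $Z=-\mathcal Q+2aT\Phi-T^2$. Fix an integer $J\ge1$ and a large constant $\Gamma$, to be chosen. For a time scale $\lambda\ge2^7$ put
\[
\eta=\Gamma/\lambda,\qquad\Lambda=\Gamma\lambda^{2\delta},\qquad
\cD_\lambda\phi=\Big(\phi,\ T\phi,\ \partial_\theta\phi,\ \frac{\Phi\phi}{\sin\theta},\ y_\lambda Y\phi,\ \frac{H\phi}{y_\lambda}\Big).
\]
For real $\xi$, let $W_r=n\xi-am/x$ and define
\[
N_0=\Lambda+|\xi|+|m|,\qquad\nu=N_0+\frac y{y_\lambda}|W_r|,\qquad\vartheta=(N_0/\nu)^{1/2}.
\]
Note that $y_\lambda^{1/2}\lesssim\vartheta\le1$. Let $\|g\|_{\lambda,z}$ be the $L^2(\mathbb R\times\Sp)$ norm of $\vartheta g$ at fixed $z$, where $\vartheta$ acts as a Fourier multiplier in $(\tau,\varphi)$. Put $\|g\|_\lambda^2=\int_0^1\|g\|_{\lambda,z}^2dz$.

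\begin{lemma}\label{mult}
Let $\fb$ be a function with $|\fb|\le1$ and $|T\fb|+|\Phi\fb|\le\beta\le1$. Then
\[
\|\fb g\|_{\lambda,z}\lesssim\big(1+\beta/(\Lambda y_\lambda)\big)^{1/2}\|g\|_{\lambda,z}.
\]
\end{lemma}

\begin{proof}
The norm with Fourier weight $N_0$ is equivalent to $\Lambda\|g\|+\|Tg\|+\|\Phi g\|$. The norm with weight $\nu$ contains in addition $y_\lambda^{-1}\|Hg\|$. By the Leibniz rule, multiplication by $\fb$ has norm $O(1)$ on the first space and $O(1+\beta/(\Lambda y_\lambda))$ on the second. By duality, the latter bound also holds for the weight $\nu^{-1}$. Now interpolate between the weights $N_0$ and $\nu^{-1}$.
\end{proof}

\begin{proposition}\label{top}
Let $\Gamma$ be large, depending only on $J$ and $a$. Let $\phi$ be smooth and vanish for $\tau\le1$, and suppose that $|\phi|_l$ and $|Y\phi|_l$ grow at most polynomially for each $l$. Then, uniformly in $\lambda$,
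\begin{equation}\label{topest}
\cE(\lambda):=\big\|y_\lambda^{-1/2}e^{-\eta\tau}\cD_\lambda Z^J\phi\big\|_\lambda\lesssim\lambda\big\|y_\lambda^{1/2}e^{-\eta\tau}Z^J\cP\phi\big\|_\lambda+\lambda^{1+4\delta J}\|e^{-\eta\tau}\phi\|_{L^2}.
\end{equation}
\end{proposition}

\begin{proof}
By Plancherel's theorem it suffices to treat one frequency $\omega=\xi+i\eta$ and one $m$. Until the last step, all constants are independent of $\Gamma$.

Let $\hat y=\lambda^{-1}\sigma(\lambda y)$, where $\sigma$ is smooth, $\sigma(t)\ge\max(t,\frac12)$, and $\sigma(t)=t$ for $t\ge1$. Define $h(z)$ by $Yh=\zeta(H\tau)\hat y^{-2}$ and $h(\frac12)=0$. Then $0\le h\lesssim\lambda$, and $\tau+h=t$ for $y\ge1/\lambda$. A computation from \eqref{P} gives
\begin{equation}\label{timelike}
\mathcal G\big(d(\tau+h),d(\tau+h)\big)\le-(H\tau)^2\hat y^{-2}+a^2 .
\end{equation}
Introduce the norms
\[
\mathbf E[v]=\eta\int e^{-2\eta h}y_\lambda^{-1}\vartheta^2|\cD_\lambda v|^2,\qquad\mathbf S[g]=\eta^{-1}\int e^{-2\eta h}y_\lambda\vartheta^2|g|^2,
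\]
where the integrals are over $[0,1]\times\Sp$.

\emph{Step 1: the two ends.} Let $v$ be supported in $y\le4/\lambda$. Near the horizon use the coordinates
\[
\tau/\lambda,\qquad\lambda z,\qquad\theta,\qquad\varphi-a\tau/(1+a^2).
\]
Near infinity use $\tau/\lambda$, $\lambda(1-z)$, $\theta$, $\varphi$. By \eqref{P}, in these coordinates $\cP$ is a wave operator with smooth coefficients, uniformly in $\lambda$. The quantity $|\cD_\lambda v|$ is equivalent to the size of $v$ and its coordinate gradient. By \eqref{timelike}, $(\tau+h)/\lambda$ is a uniformly timelike time function.

Apply the standard energy identity, with the gradient of this function as multiplier and with weight $e^{-2\Gamma(\tau+h)/\lambda}$. For large $\Gamma$, the derivative of the weight dominates the error terms. The flux through the null boundary has the good sign. Hence
\[
\Gamma\int e^{-2\eta h}|\cD_\lambda v|^2\lesssim\Gamma^{-1}\int e^{-2\eta h}|\cP v|^2.
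\]
In each end, $y_\lambda\simeq\lambda^{-1}$, and $\vartheta$ is comparable to its value on the boundary. So $\mathbf E[v]\lesssim\mathbf S[\cP v]$.

\emph{Step 2: the middle region.} Let $v$ be supported in $y\ge2/\lambda$, and let $u$ and $f$ correspond to $v$ and $\cP v$ under \eqref{conj}. Here $\eta n\lesssim\Gamma\le\nu$, and $|W|+|\omega|+|\nu'|\lesssim\nu$. Integrals in Steps 2 and 3 are over $\mathbb R_s\times\Sp$.

Put $\fm=|m|+\Lambda$ and $\mathcal B=\{|W_r|\le\frac25\fm\}$. Let $\chi$ be a fixed smooth function of $W_r/\fm$ that equals $\operatorname{sgn}W_r$ outside $\mathcal B$. From \eqref{Pom},
\begin{equation}\label{charge}
2\eta\int\chi\big(nW_r+a(m-a\xi\sin^2\theta)\big)|u|^2=\im\int\big(\chi\bar uf+\chi'\bar uu'\big).
\end{equation}
If $|\xi|\ge|m|/2$, then $\re k$ and $\xi$ do not have opposite signs. So $|W_r|\ge2|\xi|$, and $|m-a\xi\sin^2\theta|\le\frac32|W_r|$. If $|\xi|\le|m|/2$, then $|m-a\xi\sin^2\theta|\le\frac32|m|$, which is at most $\frac{15}4|W_r|$ outside $\mathcal B$. Since $n\ge4$, the coefficient of $|u|^2$ in the first integral is at least $n|W_r|/16\gtrsim n\nu$ outside $\mathcal B$.

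On the larger set $\mathcal B'=\{|W_r|\le\frac9{20}\fm\}$, the same two cases give $|\xi|\le\fm/2$. Hence $\nu\simeq N_0\simeq\fm$ and $|W_r'|\lesssim\fm$ there. Thus \eqref{charge} and the Cauchy--Schwarz inequality yield
\[
\eta\int n\nu|u|^2\lesssim\eta^{-1}\int\frac{|f|^2}{n\nu}+\frac\Gamma\fm\int_{\mathcal B}\big(|u'|^2+\fm^2|u|^2\big).
\]
Pairing \eqref{Pom} with $\eta n\nu^{-1}\bar u$ bounds $\eta\int n\nu^{-1}(|u'|^2+|\nabla u|^2)$ by the same right side. Multiply by $N_0$ and undo \eqref{conj}. We obtain
\begin{equation}\label{mid}
\mathbf E[v]\lesssim\mathbf S[\cP v]+\Gamma\int_{\mathcal B}\big(|u'|^2+\fm^2|u|^2\big).
\end{equation}

\emph{Step 3: the barrier.} We apply \eqref{mid} to $Z^Jv$, and write $u_J=Z(\omega)^Ju$ and $f_J=Z(\omega)^Jf$. On $\mathcal B'$ we have $|\re B|\ge|m|/(2\sin\theta)-\Lambda/2$. Since $\frac9{20}<\frac12$, it follows that
\[
\re(B^2-W^2)+O(\Lambda^2)\ge(\re B)^2-W_r^2+O(\Lambda^2)\gtrsim\frac{m^2}{\sin^2\theta}\qquad\text{on }\mathcal B' .
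\]
Let $0\le\chi_1\le1$ be a fixed cutoff in $W_r/\fm$, equal to $1$ on $\mathcal B$ and supported in $\mathcal B'$. Pairing the equation for $u_J$ with $\chi_1^{4J+2}\bar u_J$ gives
\begin{equation}\label{ell}
\int\chi_1^{4J+2}\big(|u_J'|^2+|\nabla u_J|^2+\Lambda^2|u_J|^2\big)\lesssim\Lambda^{-2}\int_{\mathcal B'}|f_J|^2+\Lambda^2\int\chi_1^{4J}|u_J|^2 .
\end{equation}
For fixed $s\in\mathcal B'$, let $\|u\|_j=\|(\Lambda^2-\Delta)^{j/2}u\|_{L^2(\Sp)}$. We have $|\omega|\lesssim|m|+\Lambda$, and $Z(\xi)$ is elliptic with parameter $\xi$. Therefore
\[
\|u_J\|_0\lesssim\|u\|_{2J},\qquad\|u\|_{2J+1}\lesssim\|u_J\|_1+\Lambda^{2J+1}\|u\|_0 .
\]
Young's inequality then gives, for every $\varepsilon>0$,
\[
\Lambda\chi_1^{2J}\|u_J\|_0\le\varepsilon\chi_1^{2J+1}\|u_J\|_1+C_\varepsilon\Lambda^{2J+1}\|u\|_0 .
\]
This absorbs the last term of \eqref{ell}, up to $\Lambda^{4J+2}\int|u|^2$. On $\mathcal B'$ we have $\vartheta\simeq1$ and $\Gamma\Lambda^{-2}\le\Gamma^{-1}\lesssim(\eta n)^{-1}$. So \eqref{mid} becomes
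\[
\mathbf E[Z^Jv]\lesssim\mathbf S[\cP Z^Jv]+\Gamma\Lambda^{4J+2}\int_{[0,1]\times\Sp}|v|^2 .
\]

\emph{Step 4: gluing.} Let $\chi_2$ be a fixed cutoff in $\lambda y$, equal to $1$ for $\lambda y\le2$ and to $0$ for $\lambda y\ge4$. Apply Step 1 to $\chi_2Z^J\hat\phi$, and Step 3 to $v=(1-\chi_2)\hat\phi$. The commutator $[\cP,\chi_2]$ is supported where $y\simeq1/\lambda$, and there it is a bounded combination of the components of $\cD_\lambda$. Hence
\[
\mathbf S\big[[\cP,\chi_2]Z^J\hat\phi\big]\lesssim\Gamma^{-2}\,\mathbf E[Z^J\hat\phi].
\]
This is absorbed when $\Gamma$ is large. Now fix $\Gamma$. Then $e^{-\eta h}\simeq1$, and \eqref{topest} follows.
\end{proof}

\section{The bootstrap argument}\label{boot}

\subsection{Bootstrap assumption}
For $\tau_*\ge-1$, multiply the nonlinearity by $\chi(\tau-\tau_*)$, where $\chi$ is a fixed cutoff equal to $1$ on $(-\infty,1]$ and to $0$ on $[2,\infty)$. The truncated equation satisfies the null condition uniformly in $\tau_*$. We keep the notation $F$ for its right side.

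Assume that its solution is global and that, for some small $A\ge\epsilon$,
\begin{equation}\label{BA}
|\phi|_3+\mathbf 1_{z\le1/2}\,y_\tau^{-1}|K\phi|_1\le Aw\qquad\text{for all }\tau\ge1.
\end{equation}
We will improve this, with constants independent of $\tau_*$.

Put $\phi^\sharp=(1-\chi(\tau))\phi$. It vanishes for $\tau\le1$, and $\cP\phi^\sharp=(1-\chi)F-[\cP,\chi]\phi$. On $1\le\tau\le2^8$, the local theory bounds any fixed number of derivatives of $\phi$ by $O(\epsilon)$, provided that $l_0$ is large enough. Define
\[
\Psi=\big(\phi,\ T\phi,\ \Omega\phi,\ y_\tau Y\phi,\ (1-z)y_\tau^{-1}K\phi\big).
\]
The null condition implies that $F=\mathcal N(\,\cdot\,,\Psi)$, where $\mathcal N$ vanishes to second order at $\Psi=0$. All derivatives of $\mathcal N$ with respect to $T$, $\Omega$, $y_\tau Y$ and $\Psi$ are bounded for small $\Psi$.

\subsection{Transversal derivatives}
\begin{lemma}\label{transport}
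Fix $l\ge1$, and let $0\le\beta\le1/20$. Suppose that $A$ is small and that
\[
|\phi|_{l+2}+\mathbf 1_{z\le1/2}\,y_\tau^{-1}|K\phi|_l\lesssim A\tau^\beta w .
\]
Then, for $0\le j\le\min(2,l/2)$,
\[
y_\tau^j|Y^j\Psi|_{l-2j}\lesssim A\tau^\beta w,\qquad y_\tau^j|Y^jF|_{l-2j}\lesssim A^2\tau^{2\beta}w^2 .
\]
\end{lemma}

\begin{proof}
We work in $z\le1/2$. The other half is symmetric, and simpler, because there the last component of $\Psi$ is controlled by $T\phi$ and $\Omega\phi$. Let $X=y^2Y-2\zeta H$. Differentiating \eqref{eq} gives, for $j\ge1$,
\begin{equation}\label{tr}
\big(X+2j(1-2z)y\big)Y^j\phi=Y^{j-1}F+\sum_{i<j}\mathcal T_{ij}Y^i\phi .
\end{equation}
The $\mathcal T_{ij}$ are operators of order at most two in $T$ and $\Omega$, with smooth coefficients independent of $\tau$.

We first prove a linear estimate. Let $(X+2j(1-2z)y)v=g$, with $|v|_l\le1$ at $\tau=1$. Then
\begin{equation}\label{trclaim}
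|g|_l\le\tau^\beta y_\tau^{1-j}w\quad\Longrightarrow\quad|v|_l\lesssim\tau^\beta y_\tau^{-j}w .
\end{equation}
Indeed, $X$ commutes with $T$, and its flow acts on the spheres by rotations. The integrating factor is $y^{2j}$. Follow the integral curve backwards from $(\tau,z)$. It leaves $z\ge1/4$ after a bounded parameter interval, during which $\tau$ does not increase. In $z\le1/4$ we have $X\tau\simeq1$ and $X(1/y)\simeq-1$. So at time $\tau-\sigma$ the curve has $\tilde y\simeq y/(1+y\sigma)$, and the source is weighted by $(1+y\sigma)^{-2j}$.

For $\sigma\le\tau/2$, use $\tilde y+(\tau-\sigma)^{-1}\gtrsim y_\tau/(1+y\sigma)$. This part contributes at most a constant times
\[
\tau^{\beta-1}y_\tau^{1/2-\delta-j}\int_0^\tau(1+y\sigma)^{-j-1/2+\delta}d\sigma\lesssim\tau^\beta y_\tau^{-j}w .
\]
For $\sigma\ge\tau/2$, use $|g|_l\le(\tau-\sigma)^{\beta+j-3/2+\delta}$. This part and the data contribute at most a constant times
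\[
\tau^{\beta+j-1/2+\delta}(1+y\tau)^{-2j}\lesssim\tau^\beta y_\tau^{-j}w .
\]
This proves \eqref{trclaim}.

Let $Q(\tau_1)$ be the supremum over $\tau\le\tau_1$ of $\sum_j(\tau^\beta w)^{-1}y_\tau^j|Y^j\Psi|_{l-2j}$. As long as $Q$ is small, the chain rule gives
\[
y_\tau^j|Y^jF|_{l-2j}\lesssim Q^2\tau^{2\beta}w^2\lesssim Q^2\tau^\beta w .
\]
For $j=0,1,2$ in turn, \eqref{tr} and \eqref{trclaim} now give
\[
y_\tau^{j+1}|Y^{j+1}\phi|_{l-2j}\lesssim(A+Q^2)\tau^\beta w .
\]
It remains to estimate $KY^j\phi$ for $j\ge1$ and $z\le1/4$. There $|\zeta|\simeq1$, so we may solve \eqref{tr} algebraically for $HY^j\phi$. By \eqref{KH} we get $y_\tau^{j-1}|KY^j\phi|_{l-2j}\lesssim(A+Q^2)\tau^\beta w$. Thus $Q\lesssim A+Q^2$. Since $Q(1)\lesssim\epsilon$, continuity gives $Q\lesssim A$.
\end{proof}

Taking $l=1$ and $\beta=0$, we deduce from \eqref{BA} that
\begin{equation}\label{Psi}
|\Psi|_1\lesssim Aw .
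\end{equation}

\subsection{Growth estimates}
\begin{proposition}\label{growth}
Fix $J\ge2$. If $A$ is small enough, then $|\phi|_{2J-2}\lesssim A\tau^{C+4\delta J}$. The exponent $C$ does not depend on $J$ or $\delta$.
\end{proposition}

\begin{proof}
Let $\cE(\lambda)$ be the norm \eqref{topest} of $\phi^\sharp$, for dyadic $\lambda\ge2^7$. The source is compactly supported in $\tau$. So Proposition \ref{decay} and \eqref{trclaim} show that $|\phi|_l+|Y\phi|_l\lesssim_{\tau_*,l}\tau$ for all $l$. Hence Proposition \ref{top} applies, and $\cE(\lambda)\lesssim_{\tau_*}\lambda^C$.

Use a dyadic partition of unity to write $\cP\phi^\sharp=F_0+\sum_\lambda F_\lambda$. Here $F_0$ is supported in $\tau\le2^8$ and has size $O(\epsilon)$, and $F_\lambda$ is supported in $\lambda/2\le\tau\le2\lambda$. We claim that
\begin{equation}\label{source}
\lambda\big\|y_\lambda^{1/2}e^{-\eta\tau}Z^JF_\lambda\big\|_\lambda\lesssim A\big(\cE(\lambda)+A\lambda^{C+4\delta J}\big).
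\end{equation}

Let $\Psi_\lambda$ be defined like $\Psi$, but with $\phi^\sharp$ in place of $\phi$ and $y_\lambda$ in place of $y_\tau$. The two vectors differ by smooth bounded factors on the support of $F_\lambda$. Fix $z$ and put $A_z=A\lambda^{-1}y_\lambda^{-1/2-\delta}$. By \eqref{Psi}, \eqref{KH}, the chain rule and the Gagliardo--Nirenberg inequalities on $\mathbb R\times\Sp$,
\[
Z^JF_\lambda=\fb\cdot\cD_\lambda Z^J\phi^\sharp+\mathcal R,
\]
where
\[
|\fb|+|T\fb|+|\Phi\fb|\lesssim A_z,\qquad\|e^{-\eta\tau}\mathcal R\|_{L^2}\lesssim A_z\|e^{-\eta\tau}\Psi_\lambda\|_{H^{2J-1}} .
\]
Here we have written $\Omega_i$ as a combination of $\partial_\theta$ and $\Phi/\sin\theta$; the coefficients and their $\Phi$ derivatives are bounded. The commutators $[Z^J,\Omega_i]\phi$ are included in $\mathcal R$.

By Lemma \ref{mult}, the first term enters the left side of \eqref{source} with the factor
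\[
\lambda y_\lambda^{1/2}A_z\big(1+(\Lambda y_\lambda)^{-1/2}\big)=Ay_\lambda^{-\delta}\big(1+(\Lambda y_\lambda)^{-1/2}\big)\lesssim Ay_\lambda^{-1/2}.
\]
The last step uses $y_\lambda^{-\delta}\le\lambda^\delta\le\Lambda^{1/2}$. So this term contributes $O(A\cE(\lambda))$.

For the remainder, note that $\lambda y_\lambda^{1/2}A_z\le A\Lambda$. Interpolation and the ellipticity of $Z$ give
\[
\Lambda\|e^{-\eta\tau}\Psi_\lambda\|_{H^{2J-1}}\lesssim\|e^{-\eta\tau}\cD_\lambda Z^J\phi^\sharp\|_{L^2}+\Lambda^{2J}\|e^{-\eta\tau}\Psi_\lambda\|_{L^2}.
\]
Take the $L^2$ norm in $z$. The first term on the right is $O(\cE(\lambda))$, because $y_\lambda^{1/2}\lesssim\vartheta$. The second is $O(A\lambda^{C+4\delta J})$, by \eqref{Psi}. This proves \eqref{source}.

We now pass from the scale $\lambda'$ to the scale $\lambda$. Put $\mathfrak r=\max(\lambda/\lambda',\lambda'/\lambda)$. The weights $y_\lambda$ and $\vartheta$ change by factors $O(\mathfrak r^C)$. On the support of $F_{\lambda'}$, the exponential weight changes by a smooth function of $\tau/\lambda'$. As such, that function has $C^1$ norm $O(\mathfrak r\,e^{-\lambda'/(4\lambda)})$. By Lemma \ref{mult} with $\beta=1/\lambda'$, it acts on $\|\cdot\|_{\lambda'}$ with the same bound. Hence \eqref{topest} and \eqref{source} give
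\[
\cE(\lambda)\lesssim A\lambda^{C+4\delta J}+A\sum_{\lambda'}\mathfrak r^Ce^{-\lambda'/(4\lambda)}\big(\cE(\lambda')+A\lambda'^{\,C+4\delta J}\big).
\]
Let $\mathcal S=\sup_\lambda\lambda^{-C-1-4\delta J}\cE(\lambda)$, with $C$ the largest exponent used so far. Then $\mathcal S$ is finite, and $\mathcal S\lesssim A+A\mathcal S$. So $\mathcal S\lesssim A$.

Finally, $\cE(\lambda)$ controls $Z^J\phi$ and $y_\lambda YZ^J\phi$ in $L^2(\tau\simeq\lambda)$. Ellipticity of $Z$ and the Sobolev inequalities in $z$ and on $\mathbb R\times\Sp$ complete the proof.
\end{proof}

\subsection{Closing the bootstrap}
Let $l=l_1+7$. For fixed $z$, interpolate on $[\tau,\tau+1]\times\Sp$ between \eqref{BA} and Proposition \ref{growth}. Since $y_\tau w\ge\tau^{-3/2}$, the hypothesis of Lemma \ref{transport} holds with
\[
\beta=(C+2+4\delta J)\,\frac{l+2}{2J-3}.
\]
The numbers $l$ and $C$ are absolute. So we can fix an absolute $J$ and an absolute $\delta_0\le1/100$ such that $\beta\le1/20$ for all $\delta\le\delta_0$. This also fixes $l_0$.

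Lemma \ref{transport} now gives
\begin{equation}\label{Ffinal}
\sum_{j\le2}|D^jF|_{3+l_1}\lesssim A^2\tau^{1/10}w^2\lesssim A^2\tau^{-15/8}y_\tau^{-1}.
\end{equation}
Applying Proposition \ref{decay} to $\phi^\sharp$, we obtain
\begin{equation}\label{improved}
|\phi|_3\lesssim(\epsilon+A^2)w_0,\qquad\mathbf 1_{z\le1/2}|K\phi|_3\lesssim(\epsilon+A^2)\tau^{-3/2+\delta}.
\end{equation}
We have $w_0\lesssim w$ and $\tau^{-3/2+\delta}\le y_\tau w$. Take $A=C_*\epsilon$, with $C_*$ large and then $\epsilon$ small. Then \eqref{improved} implies \eqref{BA} with $A/2$ in place of $A$.

Consider the set of $\tau_*$ for which the truncated solution is global and satisfies \eqref{BA}. It contains $\tau_*=-1$, where the equation is linear. It is closed, because \eqref{Psi} bounds $\phi$ in $C^1$ on bounded time intervals, and this is the continuation criterion for a semilinear equation. It is also open. Indeed, by Cauchy stability the compactly supported source depends continuously on $\tau_*$ in $C^\infty$. Proposition \ref{decay} then shows that the best constant in \eqref{BA} depends continuously on $\tau_*$.

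So the set is $[-1,\infty)$. The truncated solution solves \eqref{eq} for $\tau\le\tau_*+1$. Letting $\tau_*\to\infty$ proves Theorem \ref{main}, together with \eqref{dec} and the first two bounds in \eqref{hor}.

On $\mathcal H^+$, \eqref{P} reads
\begin{equation}\label{horeq}
2KY\phi+(2T-2K-4K^2+\mathcal Q)\phi=F .
\end{equation}
By \eqref{Ffinal} and \eqref{improved}, $|KY\phi|\lesssim\epsilon\tau^{-1/2}$ there. Integrating along $K$ gives the last bound in \eqref{hor}. \qed

\section{Asymptotic instabilities on the horizon}

It remains to prove \eqref{inst}. For smooth data $\mathbf d$, let $\phi_{\mathbf d}$ be the solution of $\cP\phi=0$. On $\mathcal H^+$ define
\[
\mathfrak s_0(\mathbf d)=\limsup_{\tau\to\infty}\tau^{1/2}\sup_{\Sp}|\phi_{\mathbf d}|,\qquad\mathfrak s_1(\mathbf d)=\limsup_{\tau\to\infty}\tau^{-1/2}\sup_{\Sp}|Y\phi_{\mathbf d}| .
\]
By \eqref{hor} with $F=0$, these are seminorms, and they are continuous in $C^{l_0}$.

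\begin{lemma}\label{nonzero}
If $a>1/2$, neither $\mathfrak s_0$ nor $\mathfrak s_1$ vanishes identically.
\end{lemma}

\begin{proof}
Let $m>0$ and $\omega_0=am/(1+a^2)$. Test $\cL(\omega_0)$ with a function of $\theta$ concentrated in $|\theta-\pi/2|\le m^{-1/2}$. This shows that its lowest eigenvalue satisfies
\[
L_0^2\le(m-a\omega_0)^2+O(m)=m^2(1+a^2)^{-2}+O(m).
\]
Since $a>1/2$, we can fix $m$ so that $L_0^2<4\omega_0^2$.

Let $\omega=\omega_0+i\eta$ with $\eta\downarrow0$, so that $k=i(1+a^2)\eta$. Let $\Pi$ be the Riesz projection onto the eigenvalue $L^2$ near $L_0^2$. By \eqref{jost}, $u_-$ has bounded Cauchy data at $x=|k|$. For $|k|\le x\le1$,
\[
V=4\omega_0^2-L_0^2+O(\eta+x+|k|/x).
\]
The constant term is positive, and the error has bounded integral in $s$. So $u_-$ has bounded Cauchy data at $x=1$. Meanwhile $u_+$ converges locally to a nonzero solution. Therefore $|\fw|\lesssim1$.

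Choose a source $F$ of azimuthal number $m$, compactly supported in $\{0<\tau<1,\ 0<z<1\}$, such that $\int u_+\Pi f\,ds\ne0$ at $\eta=0$. Let $\phi$ be the forward solution. It solves the homogeneous equation for $\tau\ge1$. Near the horizon, the $\Pi$ component of its Fourier--Laplace transform corresponds to $\fw^{-1}u_-\int u_+\Pi f\,ds$. By \eqref{conj} and \eqref{jost},
\[
\|\Pi\hat\phi|_{z=0}\|_{L^2(\Sp)}\gtrsim\eta^{-1/2}.
\]
Equation \eqref{horeq} gives $2ik\,\Pi Y\hat\phi=(\frac14-L^2-2i\omega+O(k))\Pi\hat\phi$ at $z=0$. Hence
\[
\|\Pi Y\hat\phi|_{z=0}\|_{L^2(\Sp)}\gtrsim\eta^{-3/2}.
\]
If $\phi=o(\tau^{-1/2})$ on $\mathcal H^+$, the first norm would be $o(\eta^{-1/2})$. If $Y\phi=o(\tau^{1/2})$, the second would be $o(\eta^{-3/2})$. So neither holds. Taking real or imaginary parts gives real data.
\end{proof}

The kernels of $\mathfrak s_0$ and $\mathfrak s_1$ are thus proper closed subspaces. The set of $\mathbf d$ on which both seminorms are positive is therefore open and dense.

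Let $\phi$ be the nonlinear solution with data $\epsilon\mathbf d$. By \eqref{Ffinal} and the local theory, $(1-\chi(\tau))(\phi-\epsilon\phi_{\mathbf d})$ satisfies the hypothesis of Proposition \ref{decay} with $l=3$, up to a factor $O_{\mathbf d}(\epsilon^2)$. Together with \eqref{horeq}, this gives
\[
\tau^{1/2}|\phi-\epsilon\phi_{\mathbf d}|+\tau^{-1/2}|Y(\phi-\epsilon\phi_{\mathbf d})|\lesssim_{\mathbf d}\epsilon^2\qquad\text{on }\mathcal H^+ .
\]
On the horizon, $\psi=\phi$ and $Y\psi=Y\phi-\phi$. So the two upper limits in \eqref{inst} are $\epsilon\,\mathfrak s_0(\mathbf d)+O(\epsilon^2)$ and $\epsilon\,\mathfrak s_1(\mathbf d)+O(\epsilon^2)$. This completes the proof of Theorem \ref{qual}. \qed

\section{Remarks on other nonlinearities}

In Definition \ref{adm}, an unweighted factor $Y\phi$ at the horizon must be paired with $K\phi$. Some such restriction is necessary, by the examples of \cite{Are3}. We do not treat products such as $\Omega\phi\cdot Y\phi$, which are also excluded in \cite{AU}. We do not treat quasilinear equations either. In particular, we make no claim about the stability of extremal Kerr under the Einstein equations.

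Theorem \ref{qual} is not meant to be optimal in every region. It gives only the rate $\tau^{-1/2}$ on $\mathcal I^+$, where \cite{Gaj} suggests $\tau^{-1}$ for extremal Kerr. For $a=0$, the horizon rates of \cite{AAG} are better than ours. For $a>1/2$, the rates for $\psi$ and $Y\psi$ on the horizon are sharp, by \eqref{inst}.

\end{document}
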